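\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The outer radius of a Hastings--Levitov cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that a Hastings--Levitov cluster $\mathrm{HL}(0)$ made of $n\ge t/c$ particles of capacity $c$ has outer radius
$$\exp\Big(cn+\sqrt{c/2}\,\big(\log\tfrac1c-\tfrac32\log\log\tfrac1c+O(1)\big)\Big),$$
where the error term is tight as $c\downarrow0$, uniformly in $n$. The coefficients do not depend on the shape of the particle. We prove corresponding expansions for the largest excess radius seen during the growth, and for the height of the stationary Hastings--Levitov aggregate. All three take the form predicted for logarithmically correlated fields.
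\end{abstract}

\section{Introduction}

A random field on $\{0,\dots,N-1\}^d$ is called \emph{logarithmically correlated} if its covariance at distance $D$ is close to $\log(N/D)$. For Gaussian fields of this kind the maximum lies within a tight error of
\begin{equation}\label{md}
m_d(N):=\sqrt{2d}\,\log N-\frac{3}{2\sqrt{2d}}\log\log N .
\end{equation}
This goes back to Bramson's work on branching Brownian motion~\cite{Br}, and was proved in general by Ding, Roy and Zeitouni~\cite{DRZ}. The factor $3/2$ is expected to be universal, but outside the Gaussian setting it has to be established model by model. Kyprianou, Lane and M\"orters~\cite{KLM} did this for homogeneous fragmentations, adapting an argument of A\"id\'ekon and Shi~\cite{AS}. They use an additive martingale to confine all particles behind a barrier, and a critical change of measure to turn the count of the confined particles into a ballot problem.
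\medskip

In this paper we establish the factor $3/2$ for planar random growth. Hastings and Levitov~\cite{HL} proposed to build aggregates by composing conformal maps, each of which attaches one particle to the unit disc. In the model $\mathrm{HL}(0)$ these maps are independent, uniformly rotated copies of one map of capacity $c$. Rohde and Zinsmeister~\cite{RZ} studied the scaling limit for fixed $c$. Norris and Turner~\cite{NT} proved that, as $c\downarrow0$, the cluster of $n\approx t/c$ particles approaches the disc of radius $e^t$. Silvestri~\cite{Si} showed that the fluctuations of the cluster map are of order $\sqrt c$ and converge to a Gaussian field with logarithmically correlated boundary values; see~\cite{NST} for extensions.

These limit theorems do not locate the outermost point of the cluster, because the limiting field is unbounded and its maximum involves every scale down to that of a single particle. The closest earlier result concerns the stationary half-plane model of Berger, Procaccia and Turner~\cite{BPT}. For this model Berger and Procaccia~\cite{BP} established logarithmic correlations. They also showed that, for some constant $C$, the image of $[0,t]$ under the map at time $t$ stays below height $\frac\pi2t+C\log t$ with high probability. To our knowledge neither the leading constant nor a lower bound of logarithmic order was known, in either geometry.
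\medskip

We determine the extremal behaviour up to tight errors. Let $R_n$ be the outer radius of the cluster after $n$ steps. Theorem~\ref{main} states that, for $n\geq t/c$,
$$\log R_n=cn+\sqrt{c/2}\,\big(\log\tfrac1c-\tfrac32\log\log\tfrac1c+O_\P(1)\big),$$
and that
$$\max_{n\le t/c}\,(\log R_n-cn)=\sqrt c\,\big(\log\tfrac1c-\tfrac34\log\log\tfrac1c+O_\P(1)\big).$$
Theorem~\ref{stat} states that the height of the stationary aggregate above $[0,t]$ at time $t$ is
$$\tfrac\pi2t+\tfrac1{\sqrt2}\big(\log t-\tfrac34\log\log t\big)+O_\P(1).$$

The method of~\cite{KLM} cannot be applied directly. There is no branching property, as every particle moves every point. Moreover, the flow of maps is Markovian from fine scales to coarse ones, whereas the barrier must be imposed in the opposite order. Our main new tool, Proposition~\ref{comp}, is a two-sided comparison with a Gaussian field which loses only a constant factor, even at the scale of the particles. It reduces the problem to Gaussian estimates, one of which we prove by the barrier argument on a tree.

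The comparison replaces particles one at a time inside a smoothed maximum, in the manner of Lindeberg and Chatterjee~\cite{Ch}, and its form is modelled on Kahane's inequality~\cite{Ka}. The martingale property of the flow, on which it rests, is used in~\cite{NT,Si}.

\section{Preliminaries and Main Results}

Let $\Delta=\{|z|>1\}$. A \emph{particle of capacity} $c\in(0,1]$ is a univalent map $F\colon\Delta\to\Delta$ with $F(z)=e^cz+O(1)$ at infinity. Schwarz's lemma gives $|F(z)|\ge|z|$. Hence there is a positive measure $\mu$ of mass $c$ on the unit circle such that
\begin{equation}\label{herg}
\log\frac{F(z)}z=c+L(z),\qquad L(z)=\int\frac{2\omega}{z-\omega}\,\mu(d\omega)=\sum_{l\ge1}\lambda_lz^{-l},\qquad\lambda_l=2\int\omega^l\,\mu(d\omega).
\end{equation}
Our only assumption is that, for a constant $\Lambda$ independent of $c$,
\begin{equation}\label{loc}
\int|1-\omega|^2\,\mu(d\omega)\le\Lambda c^2 .
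\end{equation}
This holds whenever the arc that $F$ lifts off the circle lies within $O(\sqrt c)$ of the point $1$. The standard example is the radial slit, defined by $J\circ F=e^cJ$ with $J(z)=(z+1)^2/4z$. It has length asymptotic to $2\sqrt c$ and satisfies \eqref{loc} with $\Lambda=4$.

Let $\theta_1,\theta_2,\dots$ be independent and uniform on $[0,2\pi)$, and put
$$F_m(z)=e^{i\theta_m}F(e^{-i\theta_m}z),\qquad\Phi_n=F_1\circ\dots\circ F_n .$$
The $\mathrm{HL}(0)$ \emph{clusters} are the increasing compact sets $K_n=\mathbb C\setminus\Phi_n(\Delta)$, and $R_n=\max\{|z|\colon z\in K_n\}$. Throughout we write $\eps=\sqrt c$, and $O_\P(1)$ denotes a tight family of random variables.

\begin{thm}\label{main}
Assume \eqref{loc} and fix $t>0$. As $c\downarrow0$,
\begin{align*}
Y_1&:=\eps^{-1}(\log R_n-cn)=m_1(1/\eps)+O_\P(1)\qquad\text{uniformly in }n\ge t/c,\\
Y_2&:=\eps^{-1}\max_{1\le n\le t/c}(\log R_n-cn)=m_2(1/\eps)+O_\P(1).
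\end{align*}
\end{thm}

The stationary model lives in the upper half-plane $\HH$. Let $\varphi_x(w)=x+\sqrt{(w-x)^2-1}$ be the map which attaches a vertical unit slit at $x\in\mathbb R$. Let $\tilde{\mathcal N}$ be a compensated Poisson measure of intensity $dx\,ds$. The backward process of~\cite{BPT} is the family of univalent maps $f_t\colon\HH\to\HH$ solving
\begin{equation}\label{sde}
f_t(w)=w+\frac{i\pi t}2+M_t(w),\qquad M_t(w)=\int_0^t\!\!\int_{\mathbb R}\big(\varphi_x(f_{s-}(w))-f_{s-}(w)\big)\,\tilde{\mathcal N}(dx,ds).
\end{equation}
For fixed $t$, the set $\HH\setminus f_t(\HH)$ has the law of the stationary aggregate at time $t$. Its height above $[0,t]$ is
$$h_t=\sup\{\im p\colon p\in\HH\setminus f_t(\HH),\ 0\le\re p\le t\}.$$
Here the window is measured in the aggregate, while in~\cite{BP} it is measured in the preimage.

\begin{thm}\label{stat}
As $t\uparrow\infty$, we have $h_t=\frac\pi2t+\frac12m_1(t)+O_\P(1)$.
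\end{thm}

We now introduce the two fields to be compared. For $z\in\Delta$ let
$$y(z)=\eps^{-1}\log|z|,\qquad X_n(z)=\eps^{-1}\big(\log|\Phi_n(z)/z|-cn\big).$$
We call $y(z)$ the \emph{height} of $z$. The function $X_n$ is harmonic on $\Delta\cup\{\infty\}$, and for every $y>0$,
\begin{equation}\label{sandwich}
\sup_{z\in\Delta}X_n(z)\ \le\ \eps^{-1}(\log R_n-cn)\ \le\ y+\max_{y(z)=y}X_n(z).
\end{equation}
The first inequality is the maximum principle. The second holds because the image of the circle $\{y(z)=y\}$ under $\Phi_n$ surrounds $K_n$. We may therefore work at any fixed height, however large.

Let $(\gamma_{m,l})$ be independent standard complex Gaussian variables, with $\E|\gamma_{m,l}|^2=1$, and define
$$\xi_m(z)=\eps^{-1}\re\sum_{l\ge1}\lambda_l\gamma_{m,l}z^{-l},\qquad G_n(z)=\sum_{m=1}^n\xi_m(e^{(n-m)c}z).$$
Then $\xi_m$ has the same covariance as the centred field $\eps^{-1}\re L(e^{-i\theta_m}z)$. With $G_0=0$ we have $G_n(z)=\xi_n(z)+G_{n-1}(e^cz)$. Finally, put $g(s)=s/(1+s)$.

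\begin{prop}\label{comp}
For each $\beta>0$ there is $y_0\ge2$, depending only on $\beta$, with the following property. Take finitely many integers $n_j\ge1$, points $z_j$ with $y(z_j)\ge y_0$, and weights $p_j>0$, and set
$$\mathcal Z=\sum_jp_je^{\beta X_{n_j}(z_j)},\qquad\mathcal Z'=\sum_jp_je^{\beta G_{n_j}(z_j)} .$$
Then $\E\,g(\mathcal Z'/e)\le\E\,g(\mathcal Z)\le\E\,g(e\mathcal Z')$.
\end{prop}

After Section~3 we fix one $y_0$ which works for both $\beta=3$ and $\beta=6$. The next lemma describes the Gaussian field.

\begin{lem}\label{cov}
\emph{(a)} Let $y\ge1$. Let $\eta$ be the increment of $\zeta\mapsto G_n(e^\zeta)$ along a segment of length $\eps\ell$ in $\{\re\zeta\ge\eps y\}$. There is an absolute constant $C$ such that
$$\sqrt{\Var\eta}\le C\ell/y\qquad\text{and}\qquad|\Cov(\eta,G_{n'}(z'))|\le C\ell/y\quad\text{for all }n'\text{ and }z'\in\Delta .$$
\emph{(b)} Let $z=e^{\eps(y+ix)}$ and $z'=e^{\eps(y'+ix')}$ with $y,y'\in[y_0,3y_0]$. Put $D=1+\operatorname{dist}(x-x',2\pi\eps^{-1}\mathbb Z)$. Under \eqref{loc},
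$$\Cov\big(G_n(z),G_{n'}(z')\big)=\log\frac{\min\{1/\eps,\ \eps(n+n')+D\}}{\min\{1/\eps,\ \eps|n-n'|+D\}}+O(1),$$
where the error depends only on $\Lambda$ and $y_0$. If the sum defining $G_n$ is extended to all integers $m\le n$, the same formula holds with numerator $1/\eps$.
\end{lem}

\begin{proof}
Summing a geometric series in $m$ gives
$$\Cov\big(G_n(z),G_{n'}(z')\big)=\re\sum_{l\ge1}\alpha_l\big(e^{-l|n-n'|c}-e^{-l(n+n')c}\big)(z\bar z')^{-l},\qquad\alpha_l=\frac{|\lambda_l|^2}{2c(1-e^{-2lc})}.$$
For the extended field the term $e^{-l(n+n')c}$ is absent. As $|\lambda_l|\le2c$ and $1\le x/(1-e^{-x})\le1+x$ for $x>0$, we have $\alpha_l\le1/l+2c$. Consequently
$$\sum_ll\alpha_le^{-l\eps y}\le\frac C{\eps y},\qquad\sum_ll^2\alpha_le^{-2l\eps y}\le\frac C{(\eps y)^2}.$$
These sums bound the covariances and the variance of the derivative in $\zeta$, and (a) follows by integration.

Since $1-\re\omega^l\le l^2|1-\omega|^2/2$, assumption \eqref{loc} gives $|\lambda_l|^2\ge4c^2(1-\Lambda l^2c)$. Thus $|\alpha_l-1/l|\le(\Lambda+2)lc$. Replacing $\alpha_l$ by $1/l$ therefore changes the covariance in (b) by at most $C\sum_llce^{-2l\eps}=O(1)$. The resulting series is a difference of two logarithms. Part (b) follows because $|1-e^{-a+i\phi}|$ is comparable to $\min\{1,a+|\phi|\}$ for $a>0$ and $|\phi|\le\pi$.
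\end{proof}

Theorem~\ref{main} is a consequence of the following two statements, for $d=1,2$. For every $\gamma\in(0,\sqrt{2d})$ there is $C$ such that, for all small $c$ and all $x\geq0$,
\begin{equation}\label{upper}
\P\big(Y_d>m_d(1/\eps)+x\big)\le Ce^{-\gamma x};
\end{equation}
and
\begin{equation}\label{lower}
\lim_{x\uparrow\infty}\ \limsup_{c\downarrow0}\ \P\big(Y_d<m_d(1/\eps)-x\big)=0 .
\end{equation}
For $d=1$ both are uniform in $n\ge t/c$.

We prove Proposition~\ref{comp} in Section~3, and \eqref{upper} and \eqref{lower} in Sections~4 and~5. Section~6 treats the stationary model, and Section~7 compares the results with physical predictions. The facts we need about Gaussian vectors and random walks are collected in the appendix, Section~8.

\section{Proof of Proposition~\ref{comp}}

In this section constants depend only on $\beta$. For a real vector $a=(a_j)$ put
$$\Theta(a)=g\Big(\sum_je^{a_j}\Big),\qquad\nu_0=\frac1{1+\sum_je^{a_j}},\qquad\nu_j=\nu_0e^{a_j},\qquad W_j(a)=\partial_j\Theta(a)=\nu_0\nu_j ,$$
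where $j$ runs over positive integers. Writing $\langle h\rangle=\sum_j\nu_jh_j$, with products of vectors taken coordinatewise, we have
$$D^2\Theta[h,h']=\nu_0\big(\langle hh'\rangle-2\langle h\rangle\langle h'\rangle\big),\qquad D^3\Theta[h,h,h]=\nu_0\big(\langle h^3\rangle-6\langle h\rangle\langle h^2\rangle+6\langle h\rangle^3\big).$$
Since $\sum_j\nu_j\le1$, the inequalities of Young and H\"older give
\begin{equation}\label{der}
\begin{gathered}
|D^2\Theta[h,h']|\le3\sum_jW_j\big(|h_j|^3+|h_j'|^{3/2}\big),\qquad|D^2\Theta[h,h]|\le3\sum_jW_jh_j^2,\\
|D^3\Theta[h,h,h]|\le13\sum_jW_j|h_j|^3 .
\end{gathered}
\end{equation}
All error terms will thus carry the weights $W_j$ of the first derivative. This lets us pay for them with a small correction to the exponents, which decreases as a point moves outwards.
\medskip

\emph{The interpolation.} Fix $\sigma\in\{-1,1\}$ and a constant $A\geq1$ to be chosen, and suppose $y_0\ge A$. Take the $\xi_m$ independent of the $\theta_m$. For $0\le k\le n_j$ let $Z^k_j=F_{k+1}\circ\dots\circ F_{n_j}(z_j)$, with $Z_j^{n_j}=z_j$, and define
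$$a^k_j=\log p_j+\frac\beta\eps\Big(\log\big|Z^k_j/z_j\big|-c(n_j-k)\Big)+\beta G_k(Z^k_j)+\frac{\sigma A}{y(Z^k_j)} .$$
For $k>n_j$ put $a^k_j=a^{n_j}_j$. Heights never decrease along the flow, so $0\le A/y(Z^k_j)\le1$.

Apart from this last term, $a^0$ consists of the exponents of $\mathcal Z$, and $a^k$ with $k=\max_j n_j$ consists of those of $\mathcal Z'$. As $\Theta$ is increasing, it suffices to show that
\begin{equation}\label{step}
\sigma\,\E\,\Theta(a^{k-1})\le\sigma\,\E\,\Theta(a^k)\qquad\text{for all }k\ge1 .
\end{equation}
Indeed, $\sigma=1$ then gives the upper bound of the proposition and $\sigma=-1$ the lower bound.

Fix $k$ and condition throughout on $(\theta_m)_{m>k}$. For indices with $n_j\ge k$ write $Z_j=Z^k_j$ and $y_j=y(Z_j)$, and set
\begin{gather*}
u_j=\eps^{-1}L(e^{-i\theta_k}Z_j),\qquad v_j=\re u_j,\qquad\zeta_j=\xi_k(Z_j),\\
\eta_j=G_{k-1}(F_k(Z_j))-G_{k-1}(e^cZ_j),\qquad\delta_j=\frac1{y_j}-\frac1{y(F_k(Z_j))}\ \ge0 .
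\end{gather*}
For the other indices set these quantities equal to zero. With $U=a^k-\beta\zeta$ we have
$$a^k=U+\beta\zeta,\qquad a^{k-1}=U+\beta(v+\eta)-\sigma A\delta .$$
The vector $U$ is Gaussian and is a function of $\xi_1,\dots,\xi_{k-1}$. In particular it is independent of $\theta_k$ and $\xi_k$. Given $\theta_k$, the pair $(U,\eta)$ is Gaussian.
\medskip

\emph{Estimates for one particle.} By \eqref{herg} we have $|u_j|\le2\eps/(|Z_j|-1)\le2/y_j$. For $p>1$, Jensen's inequality gives
$$\E|u_j|^p\le(2\eps)^p\,\E|Z_j-e^{i\theta_k}|^{-p}\le C_p\,\eps^p(|Z_j|-1)^{1-p}\le C_p\,\eps\,y_j^{1-p}.$$
Taking $p=3$ and $p=3/2$, we obtain
\begin{equation}\label{mom}
\E\big[\,|u_j|^3+(|u_j|/y_j)^{3/2}\big]\le C\eps/y_j^2 .
\end{equation}
The new height is $y(F_k(Z_j))=y_j+\eps+v_j$, which lies in $[y_j,y_j+2]\subset[y_j,2y_j]$. Since $\E v_j=0$, it follows that
\begin{equation}\label{gain}
0\le A\delta_j\le1,\qquad\E\,\delta_j\ge\eps/(2y_j^2).
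\end{equation}

The average of $\eta_j$ over $\theta_k$ is also exactly zero. To see this, write $G_{k-1}=\re\Gamma$ with $\Gamma$ holomorphic on $\Delta$. As $\re(c+L)\ge0$, the function $z\mapsto\Gamma(Z_je^{c+L(z)})$ is holomorphic on $\Delta\cup\{\infty\}$. Its mean over the circle $|z|=|Z_j|$ therefore equals its value $\Gamma(e^cZ_j)$ at infinity.

The segment from $\log(e^cZ_j)$ to $\log F_k(Z_j)$ has length $\eps|u_j|$, and its points have real part at least $\eps y_j$. By Lemma~\ref{cov}(a), given $\theta_k$, the standard deviation of $\eta_j$ and its covariances with all $U_i$ and all $\eta_i$ are at most $C|u_j|/y_j$.

Take $y_0$ large and let $r,r'\in[0,1]$. Given $\theta_k$, the means and covariances of $U+r\beta(v+\eta)-r'\sigma A\delta$ differ from those of $U$ by at most $2$. Write $w_j=\E\,W_j(U)$. Lemma~\ref{stab} yields
\begin{align}
\E\big[W_j\big(U+\beta(v+\eta)-r'\sigma A\delta\big)\,\big|\,\theta_k\big]&\ge e^{-20}w_j,\label{s1}\\
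\E\big[W_j\big(U+r\beta(v+\eta)\big)\,|\eta_j|^p\,\big|\,\theta_k\big]&\le C(|u_j|/y_j)^p\,w_j\qquad(0\le p\le3).\label{s2}
\end{align}
The same lemma applies to $U+r\beta\zeta$, because $\Var\zeta_i=\E v_i^2\le4/y_0^2$ for all $i$. It gives
\begin{equation}\label{s3}
\E\big[W_j(U+r\beta\zeta)\,|\zeta_j|^3\big]\le C(\E v_j^2)^{3/2}w_j\le C\,\E|u_j|^3\,w_j .
\end{equation}
None of these constants depends on $A$.
\medskip

\emph{Conclusion.} Put $Q=\eps\sum_{j\colon n_j\ge k}w_j/y_j^2$. We expand $\Theta(U+\beta(v+\eta))$ and $\Theta(U+\beta\zeta)$ about $U$ to second order, with integral remainder.

The linear terms have mean zero. The terms $D^2\Theta(U)[v,v]$ and $D^2\Theta(U)[\zeta,\zeta]$ have the same mean, since $v$ and $\zeta$ have the same covariance and are independent of $U$. This leaves $D^2\Theta(U)[v,\eta]$, $D^2\Theta(U)[\eta,\eta]$ and the two remainders. We bound them by \eqref{der}, then apply \eqref{s2} and \eqref{s3}, and finally use $|u_j|/y_j\le1$ and \eqref{mom}. The result is
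$$\big|\E\,\Theta(U+\beta(v+\eta))-\E\,\Theta(U+\beta\zeta)\big|\le C_1Q .$$
On the other hand, \eqref{s1} and \eqref{gain} give
\begin{align*}
&\sigma\,\E\big[\Theta(U+\beta(v+\eta))-\Theta(a^{k-1})\big]\\
&\qquad=A\sum_j\int_0^1\E\big[\delta_jW_j\big(U+\beta(v+\eta)-r'\sigma A\delta\big)\big]\,dr'\ \ge\ \tfrac12e^{-20}AQ .
\end{align*}
Choosing $A\geq2e^{20}C_1$, and then $y_0$, proves \eqref{step}. \qed

\section{Proof of \eqref{upper}}

We begin on a tree, where the argument of~\cite{AS,KLM} is available. Let $d\in\{1,2\}$ and $2^{h-1}<N\le2^h$. Identify the vertices of the $2^d$-ary tree of depth $h$ with the dyadic subcubes of $\{0,\dots,2^h-1\}^d$. Attach independent centred Gaussian variables of variance $\log2$ to the edges, and let $V(u)$ be their sum along the path from the root to $u$. For leaves $\pi,\pi'$ we have
\begin{equation}\label{treecov}
\Var V(\pi)=h\log2,\qquad\Cov\big(V(\pi),V(\pi')\big)\le\log\frac N{1+|\pi-\pi'|}+C .
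\end{equation}
Bounds of the following type are known for general branching random walks, see~\cite{Ma}. We include the short proof in the Gaussian case.

\begin{lem}\label{tree}
For $0<\gamma<\sqrt{2d}$ we have\quad $\displaystyle\sup_{N\ge3}\ \E\Big(\sum_{|u|=h}e^{3(V(u)-m_d(N))}\Big)^{\gamma/3}<\infty$.
\end{lem}

\begin{proof}
We may assume that $h$ is large. Put
$$T(u)=2d|u|\log2-\sqrt{2d}\,V(u),\qquad a=\tfrac32\log h,\qquad\vartheta=3/\sqrt{2d}>1 .$$
The sum in the lemma is within a constant factor of $\Sigma=\sum_{|u|=h}e^{-\vartheta(T(u)-a)}$. It suffices to show that
\begin{equation}\label{tail}
\P(\Sigma>e^{\vartheta x})\le Cxe^{-x}\qquad\text{for }x\ge1 .
\end{equation}
Exponential tilting gives the many-to-one formula
$$\E\sum_{|u|=k}\psi\big(T(u_1),\dots,T(u_k)\big)=\E\big[e^{S_k}\psi(S_1,\dots,S_k)\big]$$
for $\psi\geq0$. Here $u_1,\dots,u_k=u$ is the ancestral line of $u$, and $S$ is a centred Gaussian random walk with step variance $2d\log2$. The process $\sum_{|u|=k}e^{-T(u)}$ is a nonnegative martingale of mean one, so
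$$\P\big(T(u)<-x\text{ for some }u\big)\le e^{-x}.$$

Introduce the barrier $b_k=\big(a-3\log(h-k+1)\big)_+-x$. Call $k$ \emph{late} if $h-k+1\le\sqrt h$. If $k$ is not late then $b_k=-x$. If $k$ is late then $k\ge h/2$, and for all $j\le k$ we have $b_j\ge-x$ and $b_j\ge b_k-3\log(k-j+1)$.

By the many-to-one formula and Lemma~\ref{ballot}, the expected number of vertices at which an ancestral line first falls below the barrier in a late generation is at most
$$\sum_{k\text{ late}}\ \sum_{i<0}e^{b_k+i+1}\,Cx(1+|i|)^2h^{-3/2}\le Cxe^{-x}\sum_{k\le h}(h-k+1)^{-3}.$$
Hence, outside an event of probability $Cxe^{-x}$, every line stays above the barrier. The lines that do so contribute to $\Sigma$ a term of mean at most
$$\sum_{i\ge0}e^{a-x+i+1}\,e^{-\vartheta(i-x)}\,Cx(1+i)^2h^{-3/2}\le Cxe^{-x}e^{\vartheta x}.$$
Markov's inequality now gives \eqref{tail}.
\end{proof}

\begin{lem}\label{up}
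Take $(n_j,z_j,p_j)$ as in Proposition~\ref{comp}, together with labels $\pi_j\in\{0,\dots,N-1\}^d$ such that each label carries total weight at most $B$. Let $\bar G$ be the sum of $(G_{n_j}(z_j))_j$ and an independent centred Gaussian vector, possibly zero. Suppose that
$$\Var\bar G_j\le\log N+B,\qquad\Cov(\bar G_i,\bar G_j)\ge\log\frac N{1+|\pi_i-\pi_j|}-B .$$
Then, for $0<\gamma<\sqrt{2d}$ and $x\ge0$,
$$\P\Big(\sum_jp_je^{3X_{n_j}(z_j)}>e^{3(m_d(N)+x)}\Big)\le C(B,\gamma)\,e^{-\gamma x}.$$
\end{lem}

\begin{proof}
Let $\alpha=\gamma/3$. We have $\mathbf 1_{\{s>1\}}\le2g(s)$ and $g(s)\le s^\alpha$. By Proposition~\ref{comp} it is therefore enough to bound $\E\big(\sum_jp_je^{3(G_{n_j}(z_j)-m_d(N))}\big)^\alpha$.

The function $a\mapsto(\sum_jp_je^{a_j})^\alpha$ is convex. By Jensen's inequality we may thus replace $G_{n_j}(z_j)$ by $\bar G_j+\chi$, where $\chi$ is an independent centred Gaussian variable of variance $B+C$. By \eqref{treecov}, the covariance of this vector dominates that of $(V(\pi_j))_j$ entrywise. Its variances exceed $h\log2$ by at most a constant. Kahane's inequality \eqref{kahane} bounds the expectation by a constant times the one in Lemma~\ref{tree}.
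\end{proof}

Write $X_n(x,y)=X_n(e^{\eps(y+ix)})$ and
$$I_n=\int_0^{2\pi/\eps}\!\!\int_{2y_0-1}^{2y_0+1}e^{3X_n(x,y)}\,dy\,dx .$$
The integrand is subharmonic and periodic in $x$, so $\max_xe^{3X_n(x,2y_0)}\le I_n$. By \eqref{sandwich},
\begin{equation}\label{In}
\eps^{-1}(\log R_n-cn)\le2y_0+\tfrac13\log I_n .
\end{equation}

For $d=1$, apply Lemma~\ref{up} to Riemann sums for $I_n$, with labels $\lfloor x\rfloor$ and $N=\lceil2\pi/\eps\rceil$. Its hypotheses hold by Lemma~\ref{cov}(b), uniformly in $n\ge t/c$ and in the mesh. The bound passes to the integral, and \eqref{In} gives \eqref{upper}.

For $d=2$, let $n(k)=k\lceil1/\eps\rceil$ for $1\le k\le\lceil t/\eps\rceil$. Since $R_n$ is increasing, \eqref{In} yields
$$Y_2\le2+2y_0+\tfrac13\log\sum_kI_{n(k)} .$$
Apply Lemma~\ref{up} to Riemann sums for $\sum_kI_{n(k)}$, with labels $(k,\lfloor x\rfloor)$ and $N=\lceil(t+7)/\eps\rceil$. For $\bar G$ take the extended field of Lemma~\ref{cov}(b). In both cases $m_d(N)=m_d(1/\eps)+O(1)$, so \eqref{upper} is proved. \qed

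\section{Proof of \eqref{lower}}

Proposition~\ref{comp} controls sums of exponentials rather than maxima. We recover the maximum by using it at two values of $\beta$.

\begin{lem}\label{low}
For each $B$ and $\kappa>0$ there is $x$ such that the following holds for all large $N$. Let $(n_j,z_j)$ be indexed by $j\in\{0,\dots,N-1\}^d$, with $y(z_j)\ge y_0$ and
$$\Big|\Cov\big(G_{n_i}(z_i),G_{n_j}(z_j)\big)-\log\frac N{1+|i-j|}\Big|\le B .$$
Then $\P\big(\max_jX_{n_j}(z_j)<m_d(N)-x\big)\le\kappa$.
\end{lem}

\begin{proof}
Put $\mathcal Z_\beta=\sum_je^{\beta(X_{n_j}(z_j)-m_d(N))}$, and define $\mathcal Z'_\beta$ in the same way with $G$ in place of $X$. Since $1-g(s)=1/(1+s)$, the lower bound of Proposition~\ref{comp} gives, for $\lambda>0$,
$$\P(\mathcal Z_6\le1/\lambda)\le2\,\E\frac1{1+\lambda\mathcal Z_6}\le2\,\E\frac1{1+\lambda\mathcal Z_6'/e}.$$
The sum $\mathcal Z_6'$ is at least its largest term. By Theorem~\ref{drz}, the right-hand side is therefore at most $\kappa/2$ for large $\lambda$ and $N$. By Lemma~\ref{up} we can also arrange that $\P(\mathcal Z_3>\lambda)\le\kappa/2$. Outside these two events,
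$$\exp\Big(3\max_j\big(X_{n_j}(z_j)-m_d(N)\big)\Big)\ge\frac{\mathcal Z_6}{\mathcal Z_3}\ge\lambda^{-2}.\qedhere$$
\end{proof}

Let $N=\lfloor\min\{t,1\}/(4\eps)\rfloor$ and $z_l=e^{\eps(2y_0+il)}$ for $0\le l<N$. For $d=1$ use the family $(n,z_l)_{l}$. For $d=2$ use the family $(n(N+k),z_l)_{k,l}$ with $0\le k<N$, noting that $n(2N)\le t/c$.

By Lemma~\ref{cov}(b), both families satisfy the hypothesis of Lemma~\ref{low}, with $B$ depending only on $\Lambda$ and $t$. The first inequality in \eqref{sandwich} now gives \eqref{lower}. This completes the proof of Theorem~\ref{main}. \qed

\section{Proof of Theorem~\ref{stat}}

The stationary model is the local limit of $\mathrm{HL}(0)$ with slit particles, see~\cite{PZ}. We use this in the following form. For fixed $t$ and $w_1,\dots,w_k\in\HH$, and with $n=\lfloor\pi t/\eps\rfloor$,
\begin{equation}\label{local}
\big(X_n(e^{-2i\eps w_j})\big)_{j\le k}\ \longrightarrow\ \big(2\im M_t(w_j)\big)_{j\le k}\qquad\text{in law as }c\downarrow0 .
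\end{equation}
This can also be checked directly. Reverse the order of composition, use the coordinate $z=e^{-2i\eps w}$, and take $\pi/\eps$ steps per unit time. The particles then have intensity $dx\,ds$ and the drift is exactly $i\pi/2$. On each half-plane $\{\im w\ge y\}$, $y>0$, the centred jumps converge to $\varphi_x(w)-w$ and are bounded by $C/|w-x|$. The coefficient of \eqref{sde} is Lipschitz in $L^2(dx)$ there, so convergence of the generators gives \eqref{local}.

Fix $a<b$. For $n$ as above and $c$ small in terms of $t$, Lemma~\ref{cov}(b) gives covariance $\log(t/D)+O(1)$ on a window of length comparable to $t$. The error is independent of $c$ and $t$. Lemmas~\ref{up} and~\ref{low} therefore apply with $d=1$ and $N$ comparable to $t$, and their conclusions pass to the limit in \eqref{local}. Using Riemann sums and subharmonicity as in Section~4, we obtain
\begin{equation}\label{line}
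\max_{at\le x\le bt}\im f_t(x+iy_0)=\tfrac\pi2t+\tfrac12m_1(t)+O_\P(1).
\end{equation}
It remains to pass from this curve to the aggregate.

As $|\varphi_x(w)-w|\le\min\{1,1/|w-x|\}$, the martingale $M(w)$ has jumps of size at most one and predictable quadratic variation at most $4t$. The Burkholder--Rosenthal inequality gives $\E|M_t(w)|^6\le Ct^3$ for all $w\in\HH$ and $t\ge1$. Since $|M_t|^6$ is subharmonic,
$$\E\sup_{\im w\ge y_0}\frac{|M_t(w)|^6}{(t+|w|)^6}\le C\int_\HH\frac{t^3}{(t+|w|)^6}\,dA(w)\le\frac Ct .$$
We may thus assume that $t$ is large and that
\begin{equation}\label{disp}
|M_t(w)|\le(t+|w|)/100\qquad\text{whenever }\im w\ge y_0 .
\end{equation}

\emph{Upper bound.} Suppose that $0\le\re p\le t$ and $\im p>\max_{-t\le x\le2t}\im f_t(x+iy_0)$. For large $H$ consider the trapezium
$$\big\{w\colon\ y_0\le\im w\le H,\ \ -t-(\im w-y_0)\le\re w\le2t+(\im w-y_0)\big\}.$$
On its bottom side $\im f_t<\im p$. By \eqref{disp} we have $\im f_t>\im p$ on its top side, $\re f_t<0$ on its left side, and $\re f_t>t$ on its right side. The image of its boundary therefore winds around $p$, so $p\in f_t(\HH)$. Hence $h_t$ is at most the left-hand side of \eqref{line} with $a=-1$ and $b=2$.
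\medskip

\emph{Lower bound.} Let $w_*$ attain the maximum in \eqref{line} with $a=0.4$ and $b=0.6$. Put $p_*=f_t(w_*)$ and $h=\max\{h_t,\pi t/2\}$. We claim that $h\ge\im p_*-Cy_0$, and may suppose that $h<\im p_*$.

The function $v=\im f_t^{-1}$ is positive and harmonic on the half-strip $\{0<\re p<t,\ \im p>h\}$. By \eqref{disp}, both $p_*$ and $p'=f_t(w_*+it)$ have real part in $[t/3,2t/3]$. Moreover $\im p_*-h\le t/10$ and $\im p'-h\in[0.9t,1.1t]$.

Since $v(p')\ge t$, Harnack's inequality gives $v\ge t/C$ on the segment $[t/4,3t/4]+i(h+t/2)$. Brownian motion started at $p_*$ hits this segment before leaving the half-strip with probability at least $(\im p_*-h)/(Ct)$. Therefore
$$y_0=v(p_*)\ge(\im p_*-h)/C,$$
as claimed. By \eqref{line}, $\im p_*-\pi t/2\to\infty$ in probability. Hence $h=h_t$ with probability tending to one, and the theorem follows. \qed

\section{Physical heuristics}

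This section is informal. The prediction reviewed in~\cite{KLM} concerns a field on $N^d$ points whose $q$th exponential moment grows like $N^{d(\Psi(q)-1)}$. It places the maximum at
$$d\,\Psi'(\bar q)\log N-\frac3{2\bar q}\log\log N+O(1),\qquad\text{where }\ \bar q\,\Psi'(\bar q)=\Psi(\bar q).$$
In a fragmentation the jumps are of order one on every scale, and $\Psi$ depends on the whole dislocation measure.

In $\mathrm{HL}(0)$, a point passing from height $y$ to height $2y$ receives about $y^2$ significant kicks, each of size about $1/y$. They contribute $\log2$ to the variance, but only $O(1/y)$ to the third cumulant. The higher cumulants are therefore summable over scales, which leads to $\Psi(q)=1+q^2/(2d)$ and $\bar q=\sqrt{2d}$. The prediction becomes \eqref{md}, with $N=1/\eps$ the number of particle diameters around the circle. At a fixed time $d=1$. When time varies it acts as a second coordinate, and $d=2$. This agrees with Theorem~\ref{main}.

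Proposition~\ref{comp} can be read as saying that attaching a particle nearly preserves the law of a Gaussian free field carrying a large logarithmic term, up to an additive constant. In this respect it resembles Sheffield's coupling of the free field with the reverse Loewner flow~\cite{Sh}.

We expect $Y_1-m_1(1/\eps)$ to converge in law, for $cn\to t$ and a fixed particle shape, to a Gumbel variable shifted by the logarithm of a critical chaos mass. The shape should enter only through an additive constant. We do not prove this.

\section{Appendix on Gaussian Vectors and Random Walks}

We first state the two Gaussian results quoted above. Let $U$ and $U'$ be centred Gaussian vectors with $\Cov(U_i,U_j)\le\Cov(U'_i,U'_j)$ for all $i,j$. For $p_j\ge0$ and $0<\alpha<1$, Kahane's inequality~\cite{Ka} gives
\begin{equation}\label{kahane}
\E\Big(\sum_jp_je^{U'_j-\frac12\Var U'_j}\Big)^\alpha\le\E\Big(\sum_jp_je^{U_j-\frac12\Var U_j}\Big)^\alpha .
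\end{equation}
The second result is a special case of~\cite[Theorem~1.2]{DRZ}.

\begin{thm}\label{drz}
Fix $d$ and $B$. For each $N$ let $U^N$ be a centred Gaussian field on $\{0,\dots,N-1\}^d$ with
$$\Big|\Cov(U^N_i,U^N_j)-\log\frac N{1+|i-j|}\Big|\le B\qquad\text{for all }i,j.$$
Then $\max_jU^N_j-m_d(N)$ is tight.
\end{thm}

As this holds for every sequence of such fields, it holds uniformly over them. The next lemma concerns the functions $W_j$ of Section~3.

\begin{lem}\label{stab}
Let $U$ and $U'$ be Gaussian vectors, not necessarily centred.

\emph{(a)} If their means and their covariances differ entrywise by at most $b$, then
$$e^{-10b}\,\E\,W_j(U)\le\E\,W_j(U')\le e^{10b}\,\E\,W_j(U).$$

\emph{(b)} Let $\eta$ be centred and jointly Gaussian with $U$. Suppose that $\Var\eta\le s^2$ and $|\Cov(\eta,U_i)|\le s$ for all $i$. Then $\E[W_j(U)|\eta|^p]\le Cs^p\,\E\,W_j(U)$ for $0\le p\le3$, with $C$ absolute.
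\end{lem}

\begin{proof}
From $\partial_i\log W_j=\mathbf 1_{\{i=j\}}-2\nu_i$ we get
$$\sum_i|\partial_iW_j|\le3W_j,\qquad\sum_{i,k}|\partial_i\partial_kW_j|\le13W_j .$$
Interpolate the mean and the covariance linearly between those of $U$ and $U'$. By Gaussian integration by parts, the logarithmic derivative of $\E\,W_j$ along this path is at most $3b+13b/2$ in absolute value. This proves (a).

For (b) we may assume $s>0$. The Cameron--Martin formula and the first bound above give
$$\E\big[W_j(U)e^{\pm\eta/s}\big]=e^{\Var\eta/2s^2}\,\E\,W_j\big(U\pm\Cov(\eta,U)/s\big)\le e^{7/2}\,\E\,W_j(U).$$
Now use $|x|^p\le C(e^x+e^{-x})$.
\end{proof}

Finally, let $S$ be a centred Gaussian random walk started at zero, with fixed positive step variance. For $x\ge0$ and $k\ge1$ we have the standard estimates
\begin{equation}\label{flat}
\P\Big(\min_{j\le k}S_j\ge-x\Big)\le\frac{C(1+x)}{k^{1/2}},\qquad\P\Big(\min_{j\le k}S_j\ge0,\ S_k\le x\Big)\le\frac{C(1+x)^2}{k^{3/2}};
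\end{equation}
see the appendices of~\cite{AS,KLM}.

\begin{lem}\label{ballot}
Let $k\ge3$ and $x\ge1$. Suppose that $b_j\ge-x$ and $b_j\ge b_k-3\log(k-j+1)$ for all $j\le k$. Then, for every integer $i$,
$$\P\big(S_j\ge b_j\text{ for all }j<k,\ \ i\le S_k-b_k<i+1\big)\le Cx(1+|i|)^2k^{-3/2}.$$
\end{lem}

\begin{proof}
We first show that, for $r\ge1$ and $n\geq1$,
\begin{equation}\label{curved}
\P\big(S_j\ge-r-3\log(1+j)\text{ for all }j\le n\big)\le Cr^2n^{-1/2}.
\end{equation}
Decompose according to the time $j$ at which $S$ attains its minimum on $[0,n]$. Reversed from time $j$, the walk stays nonnegative and ends below $r+3\log(1+j)$. After time $j$ it stays above $S_j$. These two events are independent, so by \eqref{flat} the probability in \eqref{curved} is at most
$$C\sum_{j=0}^n\frac{(r+\log(1+j))^2}{(1+j)^{3/2}(n-j+1)^{1/2}}\le Cr^2n^{-1/2}.$$

Now let $n=\lfloor k/3\rfloor$. On the event in the lemma the walk stays above $-x$ for its first $n$ steps. Also $S_{k-j}-S_k\ge-1-|i|-3\log(1+j)$ for $j\le n$. These conditions involve disjoint sets of increments. By \eqref{flat} and \eqref{curved} they have probabilities at most $Cxk^{-1/2}$ and $C(1+|i|)^2k^{-1/2}$. Given those increments, $S_k$ has density at most $Ck^{-1/2}$. Multiplying the three bounds proves the lemma.
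\end{proof}

\end{document}
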